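# Exact limits of detection and estimation in sparse index models with an unknown link

Claude

*Autonomous unpublished manuscript*

**Abstract.** For sparse single- and multi-index models with Gaussian design and an arbitrary unknown link, we find the sharp detection boundary and the exact asymptotic minimax risk. The detection boundary depends on the link through two numbers, the generalized signal-to-noise ratio and the mutual information. The first also gives the sharp barrier for low-degree tests. In estimation, the minimax loss of information is exactly $\min\{I,\ s\log(p/s)/n\}$. Not knowing the link costs nothing in either problem. As a by-product, the minimax risk of sparse linear regression when $n\asymp s\log(p/s)$ is $\sigma^2\big((p/s)^{2s/n}-1\big)(1+o(1))$.

## 1. The problem and previous results

We observe $n$ independent copies of $(x,y)\in\mathbb R^p\times\mathbb R$, stacked as $(X,Y)$. Here $x$ is standard Gaussian, and $y$ depends on $x$ only through $z=B^\top x$, where
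$$B\in\mathcal B_s=\{B\in\mathbb R^{p\times d}: B^\top B=\mathrm{Id},\ B\text{ has at most }s\text{ nonzero rows}\}.$$
The *link* is the joint law of $(z,y)$. It need not be smooth or additive, nor depend on all coordinates of $z$. The number $d$ is fixed and $p\to\infty$. Put
$$\Lambda=\operatorname{Cov}(\mathbb E[z\mid y]),\qquad \lambda=\operatorname{tr}\Lambda,\qquad I=I(y;z),$$
where $I(\cdot\,;\cdot)$ is mutual information in nats.

**Detection.** For $d=1$, Lin, Zhao and Liu [1] call $\lambda$ the generalized signal-to-noise ratio. They obtain the worst-case rate $n\lambda\asymp s\log p\wedge\sqrt p$ for links with $\lambda>0$, using a test that knows $s$. They ask for an adaptive higher-criticism test and for a multi-index theory.

Sharp constants were known for the linear link, in two separate regimes.

- Ingster, Tsybakov and Verzelen [2] (see also [3]) find the boundary with unknown noise variance when $s\log p=o(n)$. They prove impossibility when $n=o(s\log p)$.
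- Reeves, Xu and Zadik [4] treat binary coefficients with $s\le p^{1/2-\delta}$ and a sufficiently large signal-to-noise ratio. Bandeira et al. [5] find the sharp low-degree threshold for this model when the signal-to-noise ratio diverges.

For general links, the polynomial order of computational barriers is studied in [6, 7].

**Estimation.** Minimax rates for the span of $B$ are known up to constants when $\Lambda$ is nonsingular and the link satisfies regularity conditions [8, 9].

For linear regression, the minimax risk is $(2+o(1))\sigma^2s\log(p/s)/n$ when $s\log(p/s)=o(n)$ [10, 11]. Verzelen [12] showed that beyond this regime it grows exponentially in $s\log(p/s)/n$, with unspecified constants in the exponent.

Sharp Bayesian thresholds are known for a known link and a discrete prior. This covers the setting of [4], sparsity $s\ge p^{8/9+\delta}$ [13], and noiseless discrete channels [14].

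## 2. New results

### 2.1 Detection

The null hypothesis is that $y$ is independent of $x$, with an arbitrary law. The *risk* of a test is its largest type I error plus its largest type II error over $\mathcal B_s$. Detection is *impossible* if every test has risk at least $1-o(1)$, even if it knows $s$ and the link.

To cover weak signals we let the link depend on $p$. Let $K\to\infty$ through powers of two, as slowly as we like, with $K^3\le\log p$. The points $j/K$ with $|j|\le K^2$ cut $\mathbb R$ into $H=2K^2+2$ cells. Write $[u]$ for the cell of $u$, coordinatewise for vectors. Define
$$\lambda_K=\mathbb E\big|\mathbb E[z\mid [y]]\big|^2,\qquad I_K=\inf\big\{I([y];[B'^\top x]): B'^\top B'=\mathrm{Id},\ \|B'-B\|\le 1/K\big\}.$$
Neither depends on $B$.

Call a sequence of links *regular* if $0<I<\infty$, $I_K\sim I$ and $\lambda-\lambda_K=o(I)$. **Every fixed link with $0<I<\infty$ is regular.** So are the weak signals $y=\varepsilon f(z)+\xi$ with $\varepsilon\to0$, $f\in L^2$ nonconstant and $\xi\sim N(0,1)$. Both facts are proved in the Appendix.

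For $0<\alpha<1/2$, let $\rho$ be the Ingster–Donoho–Jin function [15]:
$$\rho(\alpha)=\max_{0<u\le1}\Big(\frac1{1+u}-\frac\alpha u\Big)=\begin{cases}(1-\sqrt\alpha)^2,&\alpha\le1/4,\\ 1/2-\alpha,&\alpha\ge1/4.\end{cases}$$

**Theorem 1 (detection boundary).** *Let $s=p^{\alpha+o(1)}$ and $n\le p^{O(1)}$, let the links be regular, and fix $\delta\in(0,1)$. There is a test $\psi$, which uses neither $s$ nor the link, with the following properties.*

*(a) Let $0<\alpha<1/2$, and put*
$$n^*=s\log p\cdot\min\Big\{\frac{2\rho(\alpha)}{\lambda},\ \frac{1-\alpha}{I}\Big\}.$$
*If $n\le(1-\delta)n^*$, detection is impossible. If $n\ge(1+\delta)n^*$, the risk of $\psi$ tends to $0$.*

*(b) Let $1/2<\alpha<1$. If $n\lambda=o(\sqrt p)$ and $nI\le(1-\delta)s\log(p/s)$, detection is impossible. If $n\lambda_K\ge2K^2\sqrt p$ or $nI\ge(1+\delta)s\log(p/s)$, the risk of $\psi$ tends to $0$.*

Some consequences:

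- If $\lambda=0$, as in noisy phase retrieval, the threshold is $s\log(p/s)/I$ in both ranges.
- For $y=\operatorname{sign}(z)$, we get $n^*=s\log p\cdot\min\{\pi\rho(\alpha),(1-\alpha)/\log2\}$.
- For $y=\varepsilon f(z)+\xi$ with $\operatorname{Var}f=1$, we get $n^*\sim2\varepsilon^{-2}s\log p\cdot\min\{\rho(\alpha)/|\mathbb Ezf|^2,\,1-\alpha\}$.
- For $d=1$, the maximum-entropy property of the Gaussian gives $I\ge-\frac12\log(1-\lambda)$, with equality for the linear model. So the linear model maximizes $n^*$ among links with a given $\lambda$. This explains the agreement of rates found in [1].

The part of $\psi$ that attains the $\lambda$ term runs in polynomial time. The part that attains the $I$ term does not, and the next theorem gives evidence that this is unavoidable.

Say that a statistic has *order* $D$ if it is a sum of functions, square integrable under the null, each depending on $Y$ and on at most $D$ columns of $X$. This includes polynomials of degree $D$ in $X$ whose coefficients are square integrable functions of $Y$.

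**Theorem 2 (sharp low-order barrier).** *Let $s=p^{\alpha+o(1)}$ with $0<\alpha<1/2$, and let $n\le p^{O(1)}$. Take any links with $I<\infty$ and $n\lambda\le(1-\delta)2\rho(\alpha)s\log p$. Put*
$$D=\frac{s^2}{(s+n\min(I,1))\log^3p}.\tag{1}$$
*Let $Q$ be the null with the same law of $y$. There is a mixture $\bar P$ of alternatives such that every statistic $\Phi$ of order $D$ with finite variances satisfies*
$$|\mathbb E_{\bar P}\Phi-\mathbb E_Q\Phi|=o(\operatorname{sd}_{\bar P}\Phi+\operatorname{sd}_Q\Phi).$$

### 2.2 Estimation

For $0\preceq M\preceq\mathrm{Id}$, write
$$z=M^{1/2}w+(\mathrm{Id}-M)^{1/2}z_0\tag{2}$$
with $w,z_0$ independent standard Gaussian vectors. Put $J(M)=I(y;w)$.

An estimator is any $p\times d$ matrix $\hat B$ with orthonormal columns. Its accuracy is described by $\hat M=B^\top\hat B\hat B^\top B$. On a fresh observation it retains the information $I(y;\hat B^\top x)=J(\hat M)$.

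**Theorem 3 (exact minimax risk).** *Fix a link with $I<\infty$. Let $s\to\infty$, $s/p\to0$ and $s\log(p/s)/n\to\kappa\in(0,\infty)$. For every continuous loss $\varphi$ that is nonincreasing in the semidefinite order,*
$$\inf_{\hat B}\sup_{B\in\mathcal B_s}\mathbb E\,\varphi(\hat M)\ \longrightarrow\ \max\{\varphi(M):J(M)\ge I-\kappa\}.$$
*The infimum includes estimators that know the link. One estimator, which knows only $s$ and $d$, attains the limit for all links and all $\varphi$.*

The choice $\varphi(M)=2\operatorname{tr}(\mathrm{Id}-M)$ is the usual loss $\|\hat B\hat B^\top-BB^\top\|_F^2$. The choice $\varphi=I-J$ gives
$$\inf_{\hat B}\sup_B\mathbb E\big[I(y;x)-I(y;\hat B^\top x)\big]\to\min(I,\kappa).$$

**Theorem 4 (linear regression).** *Let $y=x^\top\beta+\sigma\xi$ with $\xi\sim N(0,1)$. In the regime of Theorem 3,*
$$\inf_{\hat\beta}\sup_{\|\beta\|_0\le s}\mathbb E|\hat\beta-\beta|^2\to\sigma^2(e^{2\kappa}-1).$$

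To my knowledge, Theorem 4, and Theorem 1(a) at a general fixed signal-to-noise ratio, are new even for the linear model. I do not treat correlated designs or detection at $\alpha=1/2$. The estimators use exhaustive search.

**Method.** The lower bounds use a truncated second moment, as in [2, 4, 5], and the Hermite expansion of [6]. The main new step is to truncate the energy of the Föllmer drift. One such event controls the likelihood ratios of all subsets of the support, for any link. The same drift identifies a least favourable prior when $d>1$.

## 3. Tools for the lower bounds

In this section $y$ may be vector valued, and $I<\infty$. Constants $c,C$ may depend on $d,\delta,\alpha$ and on the exponent in $n\le p^{O(1)}$.

### 3.1 The drift and the prior

Let $(Z_t)_{t\le1}$ be a standard Brownian motion in $\mathbb R^d$, and draw $y$ from the link given $z=Z_1$. We apply Föllmer's theorem [16] conditionally on $y$. In the filtration generated by $y$ and $Z$, it gives a Brownian motion $W$, independent of $y$, such that
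$$Z_t=W_t+\int_0^tv_r\,dr,\qquad v_t=\frac{\mathbb E[Z_1-Z_t\mid y,Z_t]}{1-t},\qquad I(y;Z_t)=\frac12\mathbb E\int_0^t|v_r|^2dr.\tag{3}$$

Let $A=\frac12\mathbb E\int_0^1v_tv_t^\top dt$, so that $\operatorname{tr}A=I$. The symmetric matrix $\Lambda-(\lambda/I)A$ is traceless, so it has zero diagonal in some orthonormal basis. Indeed, its quadratic form vanishes at some unit vector, and we can induct on the orthogonal complement.

The class $\mathcal B_s$ is invariant under rotations of $z$. We may therefore assume that, for a probability vector $\omega$,
$$A_{kk}=\omega_kI,\qquad\Lambda_{kk}=\omega_k\lambda.\tag{4}$$
If $I=0$, any $\omega$ will do.

Partition $\{1,\dots,s\}$ into sets $S_1,\dots,S_d$ with sizes
$$s_k\ge(1-\delta/2)\,\omega_ks+\delta s/(4d).\tag{5}$$
Take $s$ disjoint blocks of $m=\lfloor p/s\rfloor$ coordinates. In block $j$, choose a uniform position $\nu_j$ and a uniform sign $\epsilon_j$, all independently. Call this choice $\theta$. For $j\in S_k$, row $\nu_j$ of $B_\theta$ is $\epsilon_je_k^\top/\sqrt{s_k}$. All other rows vanish, so $B_\theta\in\mathcal B_s$.

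Let $U_j$ be $\epsilon_j$ times column $\nu_j$ of $X$. Under the alternative, the law $P$ of $(Y,U)$ does not depend on $\theta$. Let $Q$ be the null with the same law of $y$. Put
$$L=dP/dQ,\qquad L_T=\mathbb E_Q[L\mid Y,U_T]\quad(T\subseteq\{1,\dots,s\}).$$

For a function $F$ of $(Y,U)$, let $F_\theta$ be the resulting function of the data, and let $\bar F=\mathbb E_\theta F_\theta$. Thus $\bar L$ is the likelihood ratio of the mixture $\bar P$. Write $\theta\wedge\theta'=\{j:\nu_j=\nu_j'\}$.

### 3.2 Truncation

Let $\mathcal T$ be a family of nonempty subsets of $\{1,\dots,s\}$. Let $G$ be an event, possibly on an extension of the space carrying $P$. Define
$$\Delta_T=\mathbb E_P\big[1_G\min(1,m^{-|T|}L_T)\big],\qquad\Delta=\sum_{T\in\mathcal T}\Delta_T,$$
$$F=L\cdot P(G\mid Y,U)\cdot1\{L_T\le m^{|T|}\text{ for all }T\in\mathcal T\},\qquad F_T=\mathbb E_Q[F\mid Y,U_T].$$

**Lemma 1.** *We have $\mathbb E_QF\ge P(G)-\Delta$, and $m^{-|T|}\mathbb E_QF_T^2\le\Delta_T$ for $T\in\mathcal T$. For independent $\theta,\theta'$,*
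$$\mathbb E_{\theta,\theta'}\big[1\{\theta\wedge\theta'\in\mathcal T\}\,\mathbb E_QF_\theta F_{\theta'}\big]\le\Delta.$$

*Proof.* The first claim is a union bound.

For $T\in\mathcal T$, we have $F_T\le L_T$, and $F_T=0$ when $L_T>m^{|T|}$. Hence
$$\mathbb E_QF_T^2=\mathbb E_Q[FF_T]\le\mathbb E_P[1_G\min(L_T,m^{|T|})].$$

The event $\theta\wedge\theta'=T$ has probability at most $m^{-|T|}$. On it, $F_\theta$ and $F_{\theta'}$ are independent under $Q$ given $Y$ and the shared columns. Cauchy–Schwarz then gives $\mathbb E_QF_\theta F_{\theta'}\le\mathbb E_QF_T^2$. ∎

### 3.3 Large overlaps are controlled by $I$

**Lemma 2.** *Suppose $nI\le(1-\delta)s\log m$. Assume either the hypotheses of Theorem 1, or that the link is fixed and $n\asymp s\log m\to\infty$. Then there is an event $G$ with $P(G)\to1$ such that $\Delta_T\le m^{-\delta^2|T|/16}$ for every $T$.*

*Proof.* Realize each entry $U_{ij}$ as the endpoint of an independent Brownian motion. Put $Z_{ik}=s_k^{-1/2}\sum_{j\in S_k}U_{ij}$ and draw $y_i$ given $Z_i(1)$. The components orthogonal to the $Z_{ik}$ are independent of $(Z,Y)$. So by (3), once $Y$ is added to the filtration, $U_{ij}$ has drift $v_{ik}/\sqrt{s_k}$ for $j\in S_k$. Let
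$$G=\Big\{\sum_{i\le n}\int_0^1v_{ik}(t)^2dt\le(2-\delta)s_k\log m\ \text{ for every }k\Big\}.$$

*The probability of $G$.* By (4), the $k$th sum has mean $2nI\omega_k$. By (5), this is below the threshold by at least $cs\log m$. For a fixed link, the law of large numbers gives $P(G)\to1$.

For regular links, let $\tau=1-1/(2K^2)$. Take $B'=\sqrt\tau B+\sqrt{1-\tau}B_\perp$, where $B_\perp$ has orthonormal columns orthogonal to $B$. Then $\|B'-B\|\le1/K$, so $I(y;Z_\tau)\ge I_K$. The total energy after time $\tau$ therefore has mean $o(nI)$, and Markov's inequality makes it negligible.

Let $\chi=\int_0^\tau|v_t|^2dt$. Jensen's inequality and (3) give $\|\chi\|_q\le C_q\log K$ for each fixed $q$. For $q$ large enough,
$$n\,\mathbb E\chi^2\le n\sqrt s\,\mathbb E\chi+ns^{1-q/2}\,\mathbb E\chi^q=o(s^2).$$
Chebyshev's inequality now gives $P(G)\to1$.

*The bound on $\Delta_T$.* Let $\ell=|T|$ and $b=(1-\delta/2)\ell\log m$. Write the paths of $U_T$ as a Brownian motion $\mathsf W$ plus the integral of a drift. On $G$, this drift has total energy at most $2b$. Let $\mathsf v$ be the drift switched off when its energy reaches $2b$, and put
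$$U'=\mathsf W_1+\int_0^1\mathsf v\,dt,\qquad\mathcal E=\exp\Big(-\int_0^1\mathsf v\cdot d\mathsf W-\frac12\int_0^1|\mathsf v|^2dt\Big).$$

Then $U'=U_T$ on $G$. The energy is bounded, so Girsanov's theorem applies: under $\mathcal E\cdot P$, the pair $(Y,U')$ has its null law. The exponential martingale of $u\int\mathsf v\cdot d\mathsf W$ also gives $\mathbb E_P\mathcal E^{-u}\le e^{u(1+u)b}$ for $u>0$.

The function $\phi=\min(1,m^{-\ell}L_T)$ takes values in $[0,1]$, and $\mathbb E_Q\phi\le m^{-\ell}$. By Hölder's inequality,
$$\Delta_T\le\mathbb E_P\,\phi(Y,U')\le\big(\mathbb E_P[\mathcal E\phi(Y,U')]\big)^{\frac u{1+u}}\big(\mathbb E_P\mathcal E^{-u}\big)^{\frac1{1+u}}\le m^{-\ell u/(1+u)}e^{ub}\le m^{-\ell u(\delta/2-u)}.$$
Take $u=\delta/4$. ∎

### 3.4 Small overlaps are controlled by $\lambda$

Assume $n\le p^{c_0}$, and put $\iota=\min(I,1)+p^{-c_0}$. Let $h_a$, for $a\in\mathbb N_0^d$, be the orthonormal Hermite polynomials, and let $\zeta_a=\mathbb E[h_a(z)\mid y]$. We use hypercontractivity in the form $\|h_a\|_q\le(q-1)^{|a|/2}$ for $q\ge2$.

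**Lemma 3.** *For $a\ne0$ and $r\in\{2,3\}$, we have $\mathbb E|\zeta_a|^r\le\iota\,(C\log p)^{r|a|/2}$. For $|a|=1$, also $\mathbb E|\zeta_a|^3\le C\lambda\sqrt{\log p}+p^{-c_0}$.*

*Proof.* Let $f_y$ be the density of $z$ given $y$ relative to the standard Gaussian law $\gamma$. The squared Hellinger distance $e_y=\int(\sqrt{f_y}-1)^2d\gamma$ is at most $2$, and at most the relative entropy. So $\mathbb Ee_y\le2\iota$.

Write $\zeta_a=\int h_a(\sqrt{f_y}-1)(\sqrt{f_y}+1)\,d\gamma$. Cauchy–Schwarz gives $\zeta_a^2\le2e_y(1+\mathbb E[h_a^2\mid y])$. Hölder's inequality with $q=\log p$, followed by Jensen's inequality, yields
$$\mathbb E|\zeta_a|^r\le C\iota^{1-1/q}\big(1+\|h_a\|_{rq}^2\big)^{r/2}.$$
Since $\iota^{-1/q}\le e^{c_0}$, the first claim follows.

If $|a|=1$, then $\zeta_a$ is sub-Gaussian by Jensen's inequality, and $\mathbb E\zeta_a^2\le\lambda$. Split the expectation at $|\zeta_a|=C\sqrt{\log p}$. ∎

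Let $\ell=|T|\le D$, with $D$ as in (1). Put $t_k=|T\cap S_k|/s_k$, so that $t_k\le C\ell/s\le C/\log^3p$. By Mehler's formula, $L_T$ is under $Q$ a product of $n$ independent copies of $1+g$, where
$$g=\sum_{a\ne0}t^{a/2}\zeta_a(y)h_a(w).\tag{6}$$
Here $w_k$ is the normalized sum of one sample's entries in $T\cap S_k$. Lemma 3 shows that the series converges in $L^3(Q)$.

**Lemma 4.** *Under the hypotheses of Theorem 2, $\sum_{1\le|T|\le D}\Delta_T\to0$ for any event $G$.*

*Proof.* Split $g=g_1+g_2$ into the terms with $|a|=1$ and $|a|\ge2$. These parts are orthogonal. By (4) and (5),
$$n\,\mathbb Eg_1^2=n\sum_kt_k\Lambda_{kk}\le(1-\delta/2)\,2\rho\,\ell\log p.$$
By Lemma 3 and (1),
$$n\big(\mathbb Eg_2^2+\mathbb E|g_2|^3\big)\le Cn\iota\Big(\frac{\ell\log p}s\Big)^2\le C\ell,\qquad n\,\mathbb E|g_1|^3\le C\Big(\frac\ell s\Big)^{3/2}\big(n\lambda\sqrt{\log p}+1\big)\le C\ell.$$

For $g\ge-1$ and $0<u\le1$, Taylor's theorem gives
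$$(1+g)^{1+u}\le1+(1+u)g+\tfrac12u(1+u)g^2+C|g|^3.$$
Since $\min(1,x)\le x^u$, we obtain
$$\Delta_T\le m^{-u\ell}\,\mathbb E_QL_T^{1+u}\le\big(Cm^{-u}p^{(1-\delta/2)u(1+u)\rho}\big)^\ell.$$

Choose the $u$ that attains $\rho(\alpha)$, so that $u(1+u)\rho=u(1-\alpha)-\alpha$. There are at most $s^\ell$ sets of size $\ell$, and together they contribute at most $p^{-c\ell}$. ∎

## 4. Proofs of the detection lower bounds

To prove impossibility, it suffices to show $\mathbb E_Q\bar F\to1$ and $\mathbb E_Q\bar F^2\le1+o(1)$. Then $\bar F\to1$ in $L^1(Q)$. Since $\bar F\le\bar L$ and $\mathbb E_Q\bar L=1$, also $\bar L\to1$ in $L^1(Q)$.

In both parts of Theorem 1, Lemma 2 applies after decreasing $\delta$. Use its event $G$. Since $D\ge cs/\log^4p$,
$$\sum_{|T|>D}\Delta_T\le\sum_{\ell>D}\Big(\frac{es}\ell\,m^{-\delta^2/16}\Big)^\ell\to0.\tag{7}$$

**Theorem 1(a).** Let $\mathcal T$ contain all nonempty sets. By (7) and Lemma 4, $\Delta\to0$. Pairs with empty overlap contribute at most $1$ to $\mathbb E_Q\bar F^2$, because $F_\emptyset\le L_\emptyset=1$. Lemma 1 finishes the proof. ∎

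**Theorem 1(b).** Let $\mathcal T=\{T:|T|>D\}$. By (7) and Lemma 1, it remains to bound the pairs whose overlap $T$ has size $\ell\le D$.

Put $r_k=s_k^{-1}\sum_{j\in T\cap S_k}\epsilon_j\epsilon_j'$. By (6) and Lemma 3,
$$\mathbb E_QF_\theta F_{\theta'}\le\mathbb E_QL_\theta L_{\theta'}=\Big(\sum_ar^a\,\mathbb E\zeta_a^2\Big)^n\le\exp\Big(n\sum_k\Lambda_{kk}r_k+Cn\iota|r|^2\log^2p\Big).$$

Given $T$, the $r_k$ are independent and sub-Gaussian with variance proxy $\sigma^2=C\ell/s^2$. Such a variable satisfies
$$\mathbb Ee^{a_1r_k+a_2r_k^2}\le e^{C(a_1^2+a_2)\sigma^2}\qquad\text{when }0\le a_2\sigma^2\le1/8.$$
To see this, write $e^{a_2r^2}=\mathbb Ee^{\sqrt{2a_2}\,\xi r}$ with $\xi\sim N(0,1)$. In our case $a_2\sigma^2\le C/\log p$, by (1).

The average over signs is therefore at most $e^{\eta\ell}$, where $\eta=C(n^2\lambda^2+s\log^3p)/s^2\to0$. Finally $\ell\sim\operatorname{Bin}(s,1/m)$, so
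$$\mathbb Ee^{\eta\ell}\le\exp\big(C(n^2\lambda^2+s\log^3p)/p\big)\to1.\qquad∎$$

**Theorem 2.** Let $G$ be the whole space and $\mathcal T=\{T:1\le|T|\le D\}$. By Lemma 4, $\Delta\to0$.

Use the Hoeffding decomposition over the columns of $X$, conditionally on $Y$. The components of $F_\theta$ of order at most $D$ are finite combinations of the bounded functions $F_T$, so they lie in $L^2(Q)$.

A component of $F_\theta$ vanishes unless its set of columns is $\{\nu_j:j\in T\}$ for some $T$. In that case its norm is at most $\|F_T\|_2$. For each $T$ there are $m^{|T|}$ possible sets, each of probability $m^{-|T|}$.

Hence the components of $\bar F-1$ of order at most $D$ have total squared norm at most
$$\mathbb E_Q(1-F_\emptyset)^2+\sum_{T\in\mathcal T}m^{-|T|}\mathbb E_QF_T^2\le2\Delta,$$
by Lemma 1. Centre $\Phi$ so that $\mathbb E_Q\Phi=0$. Then $|\mathbb E_Q\bar F\Phi|\le\sqrt{2\Delta}\operatorname{sd}_Q\Phi$.

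Let $\mu=\mathbb E_{\bar P}\Phi$. The variable $1-\bar F/\bar L$ lies in $[0,1]$ and has $\bar P$-mean at most $\Delta$. So
$$|\mu-\mathbb E_Q\bar F\Phi|=\big|\mathbb E_{\bar P}[(1-\bar F/\bar L)\Phi]\big|\le\Delta|\mu|+\sqrt\Delta\operatorname{sd}_{\bar P}\Phi.$$
The two bounds prove the theorem. ∎

## 5. The adaptive test

The test combines sliced inverse regression [17] with higher criticism [15] and the maximum mutual information rule of universal decoding [18].

Group the samples into slices by the value of $[y_i]$. Let $h\le H$ be the number of nonempty slices. Let $\Pi$ be the $h\times n$ matrix whose rows are the slice indicators, scaled to unit length. Let $V_j$ be column $j$ of $\Pi X$, and put
$$N(t)=\#\{j:|V_j|^2>t\},\qquad\pi(t)=\Pr(\chi_h^2>t).$$

For every support of size $s'\ge d$, choose a $1/K$-net of the matrices with orthonormal columns and that support, with at most $(3K)^{s'd}$ points. Let $\mathcal N_{s'}$ be the union of these nets. Let $\hat I(B')$ be the mutual information of the empirical table of the pairs $([y_i],[B'^\top x_i])$.

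The test $\psi$ rejects if any of the following holds:

1. $N(t)>p\pi(t)+\sqrt{p\pi(t)}\,\log p$ for some integer $1\le t\le4\log p$.
2. $\sum_j|V_j|^2>hp+K^2\sqrt p$.
3. $n\hat I(B')>\log|\mathcal N_{s'}|+H^{d+1}\log(n+1)+2\log p$ for some $s'$ and some $B'\in\mathcal N_{s'}$.

**Level.** Under the null, given $Y$, the $V_j$ are independent standard Gaussian vectors. By Chebyshev's inequality, rules 1 and 2 fire with probability at most $4/\log p+2H/K^4$.

The method of types [18] states that an empirical law $\hat\mu$ of $n$ samples from a law $\mu$ on $k$ cells satisfies
$$\Pr\big(n\,\mathrm{KL}(\hat\mu\|\mu)>t\big)\le(n+1)^ke^{-t}.\tag{8}$$
Under the null, $\mu$ is a product law, so $\hat I\le\mathrm{KL}(\hat\mu\|\mu)$. Rule 3 therefore fires with probability at most $1/p$.

**Lemma 5.** *Uniformly over $\mathcal B_s$, the power tends to $1$ under each of these conditions:*

*(i) $\alpha<1/2$ and $n\lambda_K\ge(1+\delta)2\rho s\log p$;*

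*(ii) $n\lambda_K\ge2K^2\sqrt p$;*

*(iii) $nI_K\ge(1+\delta)s\log(p/s)$.*

This completes Theorem 1. If $nI\ge(1+\delta)(1-\alpha)s\log p$, regularity gives (iii) with a smaller $\delta$. Otherwise $n(\lambda-\lambda_K)=o(s\log p)$, so $n\ge(1+\delta)n^*$ gives (i) with a smaller $\delta$.

*Proof.* Let $\mathbf Z=XB$, and let $b_j$ be row $j$ of $B$. Given $(Y,\mathbf Z)$, we can write
$$V_j=\Gamma_j+\mu_j-\Gamma Bb_j,\qquad\mu_j=\Pi\mathbf Zb_j,$$
where $\Gamma$ is an $h\times p$ standard Gaussian matrix with columns $\Gamma_j$.

Let $\zeta_i=\mathbb E[z_i\mid[y_i]]$, which is constant on slices. By Cauchy–Schwarz,
$$\sum_i\langle z_i,\zeta_i\rangle\le\|\Pi\mathbf Z\|_F\Big(\sum_i|\zeta_i|^2\Big)^{1/2}.$$
Both sums have mean $n\lambda_K$. Both have variance at most $n\,\mathbb E|z|^2|\zeta|^2\le Cn\lambda_K\log p+1$, as one sees by splitting at $|z|^2=C\log p$. Under (i) or (ii), it follows that
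$$\sum_j|\mu_j|^2=\|\Pi\mathbf Z\|_F^2\ge(1-o_P(1))\,n\lambda_K.\tag{9}$$

*Condition (ii).* We have $\sum_j|V_j|^2=\|\Pi\mathbf Z\|_F^2+\chi^2_{h(p-d)}$. By (9), rule 2 fires.

*Condition (i).* Since $H=o(\log p)$, Chernoff's bound gives $\pi(t)\le e^{-t/2}p^{o(1)}$ for $t\le4\log p$. Also $\|\Gamma B\|_F=O_P(\sqrt H)$.

Suppose some $|\mu_j|\ge\log p$. Then $N(t)\ge1$ with high probability at $t=\lfloor4\log p\rfloor$. The threshold there is $p^{-1/2+o(1)}$, so rule 1 fires.

Now suppose all $|\mu_j|<\log p$. Let $q=\min(4\rho,1)$, for which
$$\alpha-(\sqrt q-\sqrt\rho)^2=(1-q)/2.$$
Fix $r$ with $\rho<r<\min\{q,(1+\delta)\rho\}$. At most $s$ of the $\mu_j$ are nonzero. So by (9), at least $cs/\log p$ of them satisfy $|\mu_j|^2\ge2r\log p$.

Discard the at most $d\log p$ indices with $|b_j|^2>1/\log p$. With high probability, $|\Gamma Bb_j|\le1$ for all the others. Such an index is counted in $N(t)$, with $t=\lfloor2q\log p\rfloor$, whenever
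$$\langle\Gamma_j,\mu_j/|\mu_j|\rangle>(\sqrt q-\sqrt r)\sqrt{2\log p}+1.$$
These events are conditionally independent. So with high probability at least $p^{\alpha-(\sqrt q-\sqrt r)^2-o(1)}\ge p^{(1-q)/2+c}$ of them occur.

The columns outside the support contribute $p\pi(t)-O_P(\sqrt{p\pi(t)})$, because $s\le\sqrt p$. Since $\sqrt{p\pi(t)}\le p^{(1-q)/2+o(1)}$, rule 1 fires.

*Condition (iii).* Choose $B'\in\mathcal N_s$ within $1/K$ of $B$. Its table has a law $\mu$, with marginals $\mu_1,\mu_2$ and mutual information $I'\ge I_K$. With $R=d\mu/d(\mu_1\otimes\mu_2)$,
$$n\hat I(B')=\sum_i\log R_i+n\mathrm{KL}(\hat\mu\|\mu)-n\mathrm{KL}(\hat\mu_1\|\mu_1)-n\mathrm{KL}(\hat\mu_2\|\mu_2).$$
Each subtracted term has mean at most $H^d$, since $\mathrm{KL}\le\chi^2$.

Every Gaussian cell has probability at least $e^{-CK^2}$, so $R\le e^{CK^2}$. On that range, $R\log^2R\le CK^2(R\log R-R+1)$. Hence $\operatorname{Var}(\log R_i)\le CK^2I'$, and
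$$n\hat I(B')\ge nI'-O_P\big(K\sqrt{nI'}+H^d\big).\tag{10}$$
The threshold in rule 3 at $s'=s$ is $(1+o(1))s\log(p/s)$, so that rule fires. ∎

## 6. Proof of Theorem 3

### 6.1 The function $J$

By data processing, $J$ is nondecreasing. Given $M$, use (2) to form a *derived link*, with index $z_0$ and response $(y,w)$. Its information is
$$I(y,w;z_0)=I(y;z_0\mid w)=I-J(M).$$

Let $M_\varepsilon=M+\varepsilon(\mathrm{Id}-M)$. For the Brownian motion attached to the derived link,
$$J(M_\varepsilon)-J(M)=I(y,w;Z_\varepsilon).$$
By (3), this tends to $0$ with $\varepsilon$. It is positive whenever $J(M)<I$, because Gaussian convolution is injective.

We claim that $J$ is continuous. It is lower semicontinuous because mutual information is weakly lower semicontinuous.

For the other direction, write $z=a_1+a_2+a_3+a_4$. The terms are independent Gaussians with covariances $\tau M$, $(1-\tau)M$, $\tau(\mathrm{Id}-M)$ and $(1-\tau)(\mathrm{Id}-M)$. Then
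$$J(M)-J(\tau M)=I(y;a_2\mid a_1)\le I(y;a_2,a_4\mid a_1,a_3)=I-J(\tau\,\mathrm{Id}).$$
If $M'\to M$, then eventually $(1-\varepsilon)M'\preceq M_\varepsilon$. Hence
$$\limsup J(M')\le J(M_\varepsilon)+I-J((1-\varepsilon)\mathrm{Id}).$$
The right side tends to $J(M)$ as $\varepsilon\to0$, which proves the claim.

### 6.2 Lower bound

Take $M$ with $J(M)\ge I-\kappa$. Replacing $M$ by $M_\varepsilon$ and using continuity of $\varphi$, we may assume $I-J(M)<\kappa$.

Apply Section 3.1 to the derived link, with $p-d$ coordinates and sparsity $s-d$. Put
$$B=\begin{pmatrix}M^{1/2}\\B_\theta(\mathrm{Id}-M)^{1/2}\end{pmatrix}\in\mathcal B_s.$$
The first $d$ coordinates of $x$ play the role of $w$. So the data form exactly the experiment of Section 3 for the derived link, and Lemma 2 applies for some $\delta>0$.

Fix $\varepsilon>0$ and let $\mathcal T=\{T:|T|\ge\varepsilon s\}$. Then $\Delta\le2^sm^{-c\varepsilon s}\to0$.

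We use the standard planting argument. Let $\theta'$ be a draw from the posterior. Relative to two independent priors and $Q$, the triple $(\theta,\theta',\text{data})$ has density $L_\theta L_{\theta'}/\bar L$. Also
$$L_\theta L_{\theta'}\le F_\theta F_{\theta'}+(L_\theta-F_\theta)L_{\theta'}+L_\theta(L_{\theta'}-F_{\theta'}).$$
Splitting according to whether $\bar L<\eta$, and using Lemma 1, we get for every $\eta>0$
$$\Pr(|\theta\wedge\theta'|\ge\varepsilon s)\le\eta+\Delta/\eta+2(1-\mathbb E_QF).$$
So this probability tends to $0$. By (5), $\|B_\theta^\top B_{\theta'}\|_F\le C|\theta\wedge\theta'|/s$. Therefore $\mathbb E\|B_\theta^\top B_{\theta'}\|_F^2\to0$.

Given any estimator, let $\hat\Pi$ be the projection onto the column space of the last $p-d$ rows of $\hat B$. Then
$$\mathbb E\operatorname{tr}(B_\theta^\top\hat\Pi B_\theta)=\mathbb E\big\langle\hat\Pi,\mathbb E[B_\theta B_\theta^\top\mid\text{data}]\big\rangle\le\big(d\,\mathbb E\|B_\theta^\top B_{\theta'}\|_F^2\big)^{1/2}\to0.$$
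Since $\hat B\hat B^\top\preceq\mathrm{Id}\oplus\hat\Pi$,
$$\hat M\preceq M+(\mathrm{Id}-M)^{1/2}B_\theta^\top\hat\Pi B_\theta(\mathrm{Id}-M)^{1/2}.$$
The right side tends to $M$ in probability. Hence $\mathbb E\varphi(\hat M)\ge\varphi(M)-o(1)$.

### 6.3 Upper bound

Take $K\to\infty$ with $K^3\le\min\{\log(p/s),\log n\}$. Split the sample into parts of sizes $n_2=\lceil n/\sqrt{\log(p/s)}\rceil$ and $n_1=n-n_2$.

- On the first part, maximize $\hat I$ over $\mathcal N_s$. Let $\hat S$ be the support of size $s$ whose net contains the maximizer.
- On the second part, maximize $\hat I$ over the net for $\hat S$. This gives $\hat B$.

Fix a set $S$ of size $s$ containing the true support. For a set $T$ of coordinates, let $M_T=\sum_{j\in T}b_jb_j^\top$, so that $I(y;x_T)=J(M_T)$. All estimates below are uniform in $B$.

**Step 1: $J(M_{\hat S})\ge I-\kappa-o_P(1)$.**

Let $B'$ belong to the net for $S'$, and put $T=S\cap S'$. Since the coordinates of $x$ are independent, $P([y]\mid x_{S'})=P([y]\mid x_T)$. So for every Markov kernel $q$ between cells,
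$$\mathbb E\prod_{i\le n_1}\frac{q([y_i]\mid[B'^\top x_i])}{P([y_i]\mid x_{i,T})}\le1.$$

At most $(n+1)^{H^{d+1}}=e^{o(n)}$ kernels can arise from an empirical table. Apply Markov's inequality with a union bound over these kernels and over $\mathcal N_s$. The empirical law of $[y]$ has likelihood at least that of its true law. So with high probability, for all $B'$,
$$n_1\hat I(B')\le\sum_{i\le n_1}\log\frac{P([y_i]\mid x_{i,T})}{P([y_i])}+\log|\mathcal N_s|+o(n).\tag{11}$$

Only $2^s$ sets $T$ occur. The variable $-\log P([y]\mid x_T)$ is nonnegative, with second moment at most $C\log^2H$. By the one-sided Bernstein inequality, its sample average falls $\varepsilon$ below its mean with probability at most $\exp(-cn\varepsilon^2/\log^2H)$. This is $o(2^{-s})$, because $n/s\asymp\log(p/s)\gg\log^2H$. Chebyshev's inequality handles $\sum_i\log P([y_i])$.

Thus (11) gives, for all $B'$ at once,
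$$\hat I(B')\le I([y];x_T)+\kappa+o_P(1)\le J(M_{S'})+\kappa+o_P(1).$$
By (10), the maximum of $\hat I$ is at least $I_K-o_P(1)=I-o_P(1)$. This proves Step 1.

**Step 2: $J(\hat M)\ge J(M_{\hat S})-o_P(1)$.**

Condition on $\hat S$. By (8), Pinsker's inequality and a union bound, all tables in its net are with high probability within $\ell_1$ distance $\eta$ of their laws, where
$$\eta^2=C(s\log K+H^{d+1}\log n)/n_2.$$
We have $n_2\asymp s\sqrt{\log(p/s)}\ge c\sqrt n$, so $\eta\log H\to0$. Entropies then change by at most $\eta\log(H^{d+1}/\eta)\to0$. Hence $\hat I$ is uniformly consistent on this net.

Choose $B^*$ with orthonormal columns, supported on $\hat S$, whose span contains the columns of $B$ restricted to $\hat S$. Then $R=B^\top B^*$ satisfies $RR^\top=M_{\hat S}$. Let $B''$ be a net point within $1/K$ of $B^*$. We claim that, uniformly,
$$I([y];[B''^\top x])\ge J(M_{\hat S})-o(1).$$

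It suffices to check this along subsequences on which $R\to R_\infty$. The law of $(y,B''^\top x)$ depends only on $B^\top B''$, which tends to $R_\infty$. Represent each cell by one of its points. Then the rounded pair converges in law to a pair with mutual information $J(R_\infty R_\infty^\top)$. Lower semicontinuity of mutual information and continuity of $J$ give the claim.

Since $\hat B$ maximizes $\hat I$ on the net and $J(\hat M)\ge I([y];[\hat B^\top x])$, Step 2 follows.

Together the steps give $J(\hat M)\ge I-\kappa-o_P(1)$. Compactness and continuity of $J$ and $\varphi$ finish the proof. ∎

## 7. Proof of Theorem 4

**Lower bound.** Restrict to $|\beta|^2=\sigma^2(e^{2\kappa}-1)$. This is a single-index model with $I=\kappa$. With $\hat B=\hat\beta/|\hat\beta|$, we have $|\hat\beta-\beta|^2\ge|\beta|^2(1-\hat M)$. Apply Theorem 3 with $\varphi(M)=1-M$.

**Upper bound.** The norm of $\beta$ is unbounded, so we argue directly. Split the sample as in Section 6.3. On the first part, choose the set $\hat S$ of size $s$ with the smallest residual sum of squares (RSS). On the second part, run least squares on $\hat S$.

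Let $S\supseteq\operatorname{supp}\beta$ have size $s$. For $T\subseteq S$, put $\sigma_T^2=\sigma^2+|\beta_{S\setminus T}|^2$, and let $r_T=Y-X_T\beta_T$ on the first part. The usual formula for least squares with Gaussian design gives
$$\sigma^2+\mathbb E|\hat\beta-\beta|^2=\Big(1+\frac s{n_2-s-1}\Big)\mathbb E\sigma_{S\cap\hat S}^2=(1+o(1))\,\mathbb E\sigma^2_{S\cap\hat S}.$$

For $|S'|=s$ and $T=S\cap S'$, the vector $r_T$ is independent of $X_{S'}$. So $\mathrm{RSS}(S')=|r_T|^2\eta_{S'}$, where $\eta_{S'}\sim\operatorname{Beta}(\frac{n_1-s}2,\frac s2)$. Since $\mathrm{RSS}(\hat S)\le|r_S|^2$,
$$\sigma^2_{S\cap\hat S}\le\frac{|r_S|^2}{n_1}\cdot\max_{T\subseteq S}\frac{n_1\sigma_T^2}{|r_T|^2}\cdot\max_{S'}\frac1{\eta_{S'}}.$$
We bound the $L^3$ norm of each factor.

- The first is $\sigma^2(1+o(1))$.
- For the second, take $k=\lceil\sqrt{ns}\rceil$ and use $\mathbb E(\chi^2_{n_1})^{-k}\le(n_1-2k)^{-k}$. Its $L^k$ norm is at most $2^{s/k}n_1/(n_1-2k)\to1$.
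- For the third, take $a=(n_1-s)/2-1$. Then $\mathbb E\eta_{S'}^{-a}=\binom{a+s/2}{s/2}=e^{o(n)}$. Its $L^a$ norm is at most $\big(\binom pse^{o(n)}\big)^{1/a}\to e^{2\kappa}$.

Hölder's inequality gives $\mathbb E\sigma^2_{S\cap\hat S}\le\sigma^2(e^{2\kappa}+o(1))$, uniformly in $\beta$. ∎

## Appendix: regular links

**Fixed links.** Martingale convergence gives $\lambda_K\to\lambda$. Data processing gives $I_K\le I$. If $\|B'-B\|\le1/K$, then $([y],[B'^\top x])$ converges in law to $(y,z)$. So lower semicontinuity gives $I_K\to I$.

**Weak signals.** Let $y=\varepsilon f(z)+\xi$ with $\varepsilon\to0$ and $\operatorname{Var}f=1$. Then $I\le\frac12\log(1+\varepsilon^2)\le\varepsilon^2/2$.

For bounded $a$, and centred $b(x)$ that is bounded or a coordinate of $z$, Taylor's theorem and dominated convergence give
$$\mathbb E[a(y)b]=\varepsilon\,\mathbb E[\xi a(\xi)]\,\mathbb E[fb]+o(\varepsilon).$$
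The error is uniform for fixed bounds on $a$ and $b$. Choose $a$ to be a bounded function of $[y]$ with $a(\xi)$ close to $\xi$ in $L^2$.

First take $b$ to be a bounded function of $[B'^\top x]$ close to $f-\mathbb Ef$ in $L^2$. The Donsker–Varadhan inequality with test function $\varepsilon ab$ gives
$$I([y];[B'^\top x])\ge\varepsilon^2\Big(\mathbb E[\xi a(\xi)]\,\mathbb E[fb]-\tfrac12\mathbb Ea(\xi)^2\,\mathbb Eb^2-o(1)\Big).$$
Hence $I_K\sim I\sim\varepsilon^2/2$. Taking $b=z_k$ instead, Cauchy–Schwarz gives $\lambda_K\ge\varepsilon^2|\mathbb Ezf|^2-o(\varepsilon^2)$.

It remains to bound $\lambda$ from above. Fix $R$. Uniformly for $|y|\le R$, the density of $z$ given $y$ is $1+\varepsilon y(f-\mathbb Ef)+o(\varepsilon)$ in $L^2(\gamma)$. Put $c_R=\mathbb E[\xi^21\{|\xi|\le R\}]$. This range of $y$ contributes $\varepsilon^2(c_R|\mathbb Ezf|^2+o(1))$ to $\lambda$. By Fatou's lemma it contributes at least $\varepsilon^2(c_R/2-o(1))$ to $I$.

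Since $|\mathbb E[z\mid y]|^2\le2\,\mathrm{KL}(P_{z|y}\|\gamma)$, the range $|y|>R$ contributes at most $\varepsilon^2(1-c_R+o(1))$ to $\lambda$. Letting $R\to\infty$ gives $\lambda=\varepsilon^2|\mathbb Ezf|^2+o(\varepsilon^2)=\lambda_K+o(I)$. ∎

## References

1. Q. Lin, Z. Zhao, J. S. Liu. Global testing under sparse alternatives for single index models. arXiv:1805.01820.
2. Yu. Ingster, A. Tsybakov, N. Verzelen. Detection boundary in sparse regression. arXiv:1009.1706.
3. E. Arias-Castro, E. Candès, Y. Plan. Global testing under sparse alternatives. *Ann. Statist.*, 2011.
4. G. Reeves, J. Xu, I. Zadik. The all-or-nothing phenomenon in sparse linear regression. arXiv:1903.05046.
5. A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein, I. Zadik. The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. arXiv:2205.09727.
6. A. Damian, L. Pillaud-Vivien, J. Lee, J. Bruna. Computational-statistical gaps in Gaussian single-index models. arXiv:2403.05529.
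7. S. Chen, B. Wu, M. Lu, Z. Yang, T. Wang. Can neural networks achieve optimal computational-statistical tradeoff? arXiv:2606.15219.
8. Q. Lin, X. Li, D. Huang, J. S. Liu. On the optimality of sliced inverse regression in high dimensions. arXiv:1701.06009.
9. D. Huang, S. Tian, Q. Lin. On the structural dimension of sliced inverse regression. arXiv:2305.04340.
10. W. Su, E. Candès. SLOPE is adaptive to unknown sparsity and asymptotically minimax. arXiv:1503.08393.
11. Y. Guo, S. Ghosh, H. Weng, A. Maleki. A note on the minimax risk of sparse linear regression. arXiv:2405.05344.
12. N. Verzelen. Minimax risks for sparse regressions: ultra-high-dimensional phenomenons. arXiv:1008.0526.
13. C. Luneau, J. Barbier, N. Macris. Information theoretic limits of learning a sparse rule. arXiv:2006.11313.
14. J. Niles-Weed, I. Zadik. It was "all" for "nothing". arXiv:2102.12422.
15. D. Donoho, J. Jin. Higher criticism for detecting sparse heterogeneous mixtures. *Ann. Statist.*, 2004. The boundary is due to Yu. Ingster, *Math. Methods Statist.*, 1997.
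16. H. Föllmer. An entropy approach to the time reversal of diffusion processes, 1985. See also J. Lehec, Representation formula for the entropy and functional inequalities, *Ann. Inst. H. Poincaré Probab. Statist.*, 2013.
17. K.-C. Li. Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.*, 1991.
18. I. Csiszár, J. Körner. *Information Theory*, 2nd ed., 2011. The maximum mutual information decoder is due to V. Goppa (1975).
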